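\documentclass[12pt]{amsart}
\usepackage[top=4.2cm, bottom=4cm, left=2.4cm, right=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{obs}[lemma]{Remark}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{theorem-no-number}{Theorem}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pair}{\mathcal{P}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\Strip}{\textup{Strip}}

\title{Green's divergence theorem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent\textbf{Abstract.}
We prove that geodesic rays diverge uniformly in the universal cover of every closed three-manifold without conjugate points whose fundamental group is Gromov-hyperbolic. In particular the cover is a visibility manifold and the geodesic flow is topologically transitive. We also show that, without a cocompact action, uniform divergence is false: in every dimension at least three it fails for an explicit complete, simply connected manifold with bounded curvature and no conjugate points.\par}

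\tableofcontents

\section{Introduction}

Let $\X$ be a complete, simply connected Riemannian manifold without conjugate points. Two distinct geodesic rays issuing from the same point of $\X$ never meet again, and it is an old problem to decide whether they must move away from each other.

We say that \emph{geodesic rays diverge} if $\sfd(\gamma(t),\gamma'(t))\to+\infty$ for every two such rays. They \emph{diverge uniformly at $x\in\X$} if for all $\theta,A>0$ there exists $T$ such that
\[
\gamma(0)=\gamma'(0)=x,\quad \angle(\dot\gamma(0),\dot\gamma'(0))\ge\theta,\quad t\ge T\quad\Longrightarrow\quad \sfd(\gamma(t),\gamma'(t))>A.
\]
They \emph{diverge uniformly} if $T$ can be chosen independently of $x$. For surfaces the answer is classical (cp. \cite{Gre54,Gre56,Ebe72}).

\begin{theorem-no-number}[Green, Eberlein]
Let $M$ be a closed surface of genus at least two without conjugate points. Then geodesic rays diverge in its universal cover, which is a uniform visibility manifold.
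\end{theorem-no-number}

Here \emph{uniform visibility} means that for every $\theta>0$ there exists $L$ such that, for every $x\in\X$, every geodesic segment at distance at least $L$ from $x$ is seen from $x$ under an angle at most $\theta$.

L.W.Green \cite{Gre56} also treated manifolds of higher dimension with curvature bounded below. As P.Eberlein observed, that argument is incomplete: a Jacobi field vanishing at a point is unbounded, but one needs its growth to be uniform in the direction of the geodesic (cp. \cite{Ebe73,EO76}). Since then divergence has been obtained under additional conditions on the Jacobi fields, such as the absence of focal points (cp. \cite{EO76}).

The question is open even for closed manifolds that carry another metric of negative curvature, as recorded by V.Climenhaga, G.Knieper and K.War in \cite[\S 2.1]{CKW21}. For these manifolds divergence is equivalent to visibility. It is a standing assumption in the recent work on measures of maximal entropy \cite{CKW21,Wu24,Kni25} and on structural stability \cite{PR23}.
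\vspace{2mm}

Our main result solves this problem in dimension three. All manifolds are smooth and connected.

\begin{theorem}
\label{theo:main}
Let $M$ be a closed Riemannian three-manifold without conjugate points and with Gromov-hyperbolic fundamental group. Then geodesic rays diverge uniformly in its universal cover $\X$, and $\X$ is a uniform visibility manifold.
\end{theorem}

The theorem applies to every metric without conjugate points on a closed hyperbolic three-manifold. It follows that the geodesic flow of every such metric is topologically transitive, see Corollary \ref{cor:transitive}. It also follows that in dimension three the divergence assumption can be deleted from the results of \cite{CKW21} and \cite{Kni25}.

The dimension is used only in the last step of the proof. In general, given a geodesic line $\gamma$ of $\X$, let $\Strip(\gamma)$ be the union of the geodesic lines that lie in a bounded neighbourhood of $\gamma$. A subset of $\X$ is \emph{countably $k$-rectifiable} if, up to a set of zero $k$-dimensional Hausdorff measure $\Haus^k$, it is covered by countably many Lipschitz images of $\R^k$.

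\begin{theorem}
\label{theo:strips}
Let $M$ be a closed Riemannian manifold of any dimension, without conjugate points and with Gromov-hyperbolic fundamental group. Suppose that $\Strip(\gamma)$ is countably $3$-rectifiable for every geodesic line $\gamma$ of the universal cover $\X$. Then geodesic rays diverge uniformly, and $\X$ is a uniform visibility manifold.
\end{theorem}

The assumption is automatic in dimension three. In any dimension it holds, for instance, if all strips have Hausdorff dimension smaller than $3$.
\vspace{2mm}

We do not estimate the growth of Jacobi fields. Instead we use a recurrence argument, which resembles the asymptotic method used by N.Cavallucci \cite{Cav24} to compute the entropy of geodesic flows when the local geometry is not under control. In that work Birkhoff's theorem makes a typical geodesic return near an orbit of the group, an element of the group carries the return to a fixed ball, and convexity of the distance controls the whole segment through its two endpoints.

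We use recurrence for a different flow. A failure of divergence produces two parallel lines together with two limits $u,w$ of distance functions, whose difference takes distinct values on the two lines. These configurations form a flow with compact quotient, and its returns give deck transformations $g_n$. In our setting the distance is not convex. Its role is played by Lemma \ref{lemma:two_endpoints}, which determines the direction of a long segment from the values of $u$ at its endpoints. The lemma shows that $u-w$ is almost critical at the points of a fixed ball that are almost minimally displaced by $g_n$. In the limit we find a \emph{connected} set of critical points on which $u-w$ is not constant, and in dimension three this contradicts Sard's theorem.

Two further ingredients have a history. The connectedness of the sets of small displacement comes from C.Croke and V.Schroeder \cite{CS86}, and it was combined with a Sard-type argument by S.Ivanov and V.Kapovitch \cite{IK14} to compare the Busemann functions of the axes of a single deck transformation. Sard-type arguments on two-dimensional transversals were used in Aubry-Mather theory by J.Mather \cite{Mat03} and by A.Fathi, A.Figalli and L.Rifford \cite{FFR09}. What is new here is the construction of a connected critical set along geodesics that need not be periodic.
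\vspace{2mm}

The use of the group is not an artifact of the proof. A bound on the curvature, which is all that Green assumed, does not give uniform divergence even at a single point.

\begin{theorem}
\label{theo:example}
The metric
\[
dr^2+(1+e^{-2r})\,dx^2+(1+e^{2r})\,dy^2
\]
on $\R^3$ is complete, has sectional curvature in $[-1,\frac14]$ and has no conjugate points. However, geodesic rays do not diverge uniformly at the origin: there are pairs of geodesics $\gamma_n,\gamma_n'$ issuing from the origin at an angle larger than $\frac12$, and times $T_n\to+\infty$, such that $\sfd(\gamma_n(T_n),\gamma_n'(T_n))\le 6$.
\end{theorem}

Products with Euclidean spaces give examples in every dimension at least three. The uniformity missing from Green's argument is therefore false in general, see also Remark \ref{rmk:Jacobi}.

We do not know if Theorem \ref{theo:main} holds in dimension at least four, or for closed three-manifolds whose fundamental group is not hyperbolic. Remark \ref{rmk:dimension} explains where the proof stops. We also do not know if the non-uniform version of divergence can fail under a curvature bound, since the geodesics of Theorem \ref{theo:example} depend on $n$.

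\subsection{Organization of the paper}
Section \ref{sec:preliminaries} collects the facts we need about hyperbolicity, distance functions and critical values. In Section \ref{sec:displacement} we study the points that are almost minimally displaced by a deck transformation. In Section \ref{sec:pairs} we introduce the flow of calibrated pairs. The last two sections contain the proofs of the main theorems.

\section{Preliminaries}
\label{sec:preliminaries}

Until the end of Section \ref{sec:proof_main}, $M=\Gamma\backslash\X$ is a closed manifold without conjugate points, $\X$ is its universal cover and $\Gamma$ is Gromov-hyperbolic. Geodesics have unit speed.

Every geodesic of $\X$ is minimizing. Two points $x,y$ are joined by a unique segment $[x,y]$, which depends continuously on them, and $\sfd$ is smooth off the diagonal. Every $g\in\Gamma\setminus\{\textup{id}\}$ has an \emph{axis}, i.e. a line $a$ with $ga(t)=a(t+\ell)$, obtained by lifting a closed geodesic of $M$. The number $\ell=\ell(g)>0$ satisfies
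\begin{equation}
\label{eq:translation_length}
\ell(g)=\lim_{j\to+\infty}\frac{\sfd(z,g^jz)}{j}\le \sfd(z,gz)\quad\text{for every } z\in\X.
\end{equation}

\subsection{Gromov hyperbolicity}
We write $(y,z)_x=\frac12(\sfd(x,y)+\sfd(x,z)-\sfd(y,z))$. Since $\X$ is quasi-isometric to $\Gamma$, there exists $\delta>0$ such that
\begin{equation}
\label{eq:hyp}
(x,z)_p\ge\min\{(x,y)_p,(y,z)_p\}-\delta
\end{equation}
for all $x,y,z,p\in\X$. Equivalently,
\begin{equation}
\label{eq:four}
\sfd(x,y)+\sfd(z,p)\le\max\{\sfd(x,z)+\sfd(y,p),\ \sfd(x,p)+\sfd(y,z)\}+2\delta.
\end{equation}

\begin{lemma}
\label{lemma:hyp}
Let $x,y,y'\in\X$.
\begin{itemize}
\item[(i)] If $\gamma,\gamma'$ parametrize $[x,y],[x,y']$ starting from $x$, then
\[\sfd(\gamma(t),\gamma'(t))\le4\delta+2\max\{0,t-(y,y')_x\}.\]
\item[(ii)] $\sfd(x,[y,y'])\le(y,y')_x+2\delta$.
\item[(iii)] Two segments whose endpoints are pairwise at distance at most $D$ are at Hausdorff distance bounded in terms of $D$ and $\delta$.
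\end{itemize}
\end{lemma}
\begin{proof}
Applying \eqref{eq:hyp} twice we get $(\gamma(t),\gamma'(t))_x\ge\min\{t,(y,y')_x\}-2\delta$, which is (i). For (ii) choose $p\in[y,y']$ with $(y,p)_x=(p,y')_x$. The sum of these two products is $\sfd(x,p)+(y,y')_x$, and \eqref{eq:hyp} gives the claim. Item (iii) follows by applying (i) twice, to the two segments and a diagonal.
\end{proof}

The next estimates are also standard. We include the proof in order to fix the constants.

\begin{lemma}
\label{lemma:axis}
Let $g\in\Gamma\setminus\{\textup{id}\}$ have axis $a$, let $\ell=\ell(g)$ and let $z\in\X$.
\begin{itemize}
\item[(i)] If $\ell>5\delta$ then $\sfd(z,gz)\ge\ell+2\sfd(z,a)-10\delta$.
\item[(ii)] If $\sfd(z,gz)>6\delta$ and $(g^{-1}z,gz)_z\le2\delta$ then $\ell\ge\sfd(z,gz)-6\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $p\in a$ be closest to $z$ and set $D=\sfd(z,p)$. Lemma \ref{lemma:hyp}.(ii) gives $\sfd(z,q)\ge D+\sfd(p,q)-4\delta$ for every $q\in a$. Taking $q=g^{\pm1}p$ and using \eqref{eq:four} we obtain
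\[
2D+2\ell-8\delta\le\sfd(z,gp)+\sfd(gz,p)\le\max\{\sfd(z,gz)+\ell,\,2D\}+2\delta.
\]
Since $\ell>5\delta$, the maximum is attained by the first term.

(ii) Set $D=\sfd(z,gz)$. We claim that $(z,g^{j+1}z)_{g^jz}\le3\delta$ for every $j\ge1$. This is true for $j=1$. If it is true for $j-1$, then $(z,g^{j-1}z)_{g^jz}\ge D-3\delta>3\delta$. Since $(g^{j-1}z,g^{j+1}z)_{g^jz}\le2\delta$, inequality \eqref{eq:hyp} gives the claim for $j$. Therefore $\sfd(z,g^{j+1}z)\ge\sfd(z,g^jz)+D-6\delta$, and we conclude by \eqref{eq:translation_length}.
\end{proof}

\subsection{Distance functions and their limits}
Let $-k^2$, with $k>0$, be a lower bound for the curvature of $M$. In the absence of conjugate points, the classical Riccati estimate says that the shape operator of a sphere of radius $r$ has norm at most $k\coth(kr)$ (cp. \cite[\S 2]{Ebe73}). So there exists $\kappa\ge1$ such that the Hessian of $\sfd(y,\cdot)$ has norm at most $\kappa$ outside $B(y,1)$, for every $y\in\X$.

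Let $\F$ be the class of $C^1$ functions $u\colon\X\to\R$ such that $|\nabla u|=1$ and $\nabla u$ is $\kappa$-Lipschitz, where vectors are compared by parallel transport along geodesics. Consider a sequence of elements of $\F$, or of functions $\pm\sfd(y_n,\cdot)+c_n$ with $y_n\to\infty$. If it is bounded at one point then, by Ascoli-Arzel\`a's Theorem, it subconverges in $C^1_{\rm loc}$ to an element of $\F$. In particular, locally uniform convergence in $\F$ implies convergence of the gradients.

A function $u\in\F$ is $1$-Lipschitz and it grows with unit speed along the integral curves of $\nabla u$. Hence these curves are geodesic lines, and we say that they are \emph{calibrated} by $u$. The following lemma is our substitute for convexity. Its main feature is that the estimate does not deteriorate with the length of the segment.

\begin{lemma}
\label{lemma:two_endpoints}
Let $u\in\F$ and let $c\colon[0,D]\to\X$ be a geodesic with $D\ge2$. Then for every $t\in[0,D]$ it holds that
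\[
|\dot c(t)-\nabla u(c(t))|^3\le16\kappa\,\big(D-u(c(D))+u(c(0))\big).
\]
\end{lemma}
\begin{proof}
The function $\eta(s)=|\dot c(s)-\nabla u(c(s))|$ is $\kappa$-Lipschitz and at most $2$. Moreover,
\[
D-u(c(D))+u(c(0))=\int_0^D\big(1-\langle\nabla u,\dot c\rangle\big)\,ds=\frac12\int_0^D\eta^2\,ds.
\]
Finally, $\eta\ge\eta(t)/2$ on a subinterval of $[0,D]$ of length $\eta(t)/(2\kappa)\le1$.
\end{proof}

\subsection{Critical values}
We need a variant of the two-dimensional case of Bates' version of Sard's theorem \cite{Bat93}.

\begin{lemma}
\label{lemma:Sard}
Let $b\colon\X\to\R$ be a $C^1$ function with Lipschitz gradient, and let $A\subseteq\{\nabla b=0\}$ be countably $2$-rectifiable. Then $b(A)$ has zero Lebesgue measure.
\end{lemma}
\begin{proof}
If $p$ is a critical point then $|\nabla b(q)|\le C\sfd(p,q)$ and $|b(q)-b(p)|\le C\sfd(p,q)^2$ for every $q$. So $b$ maps $\Haus^2$-null sets of critical points to null sets. It remains to show that $b(\varphi(E))$ is null, where $\varphi\colon\R^2\to\X$ is Lipschitz and $E=\{e\in[0,1]^2\,:\,\nabla b(\varphi(e))=0\}$. Since $\varphi$ maps null sets to $\Haus^2$-null sets, it is enough to consider the density points of $E$.

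Integrating $\nabla b$ along the images of straight segments we get, for $e\in E$,
\[
\textup{diam}\,b(\varphi(B(e,r)))\le C'r\sup_{e'\in B(e,r)}\textup{dist}(e',E).
\]
If $e$ is a density point, the right hand side is $o(r^2)$. Fix $\varepsilon>0$. By the $5r$-covering lemma there are disjoint balls $B(e_i,r_i)$, with $e_i\in E$ and $r_i\le1$, such that the balls $B(e_i,5r_i)$ cover the density points and $\textup{diam}\,b(\varphi(B(e_i,5r_i)))\le\varepsilon r_i^2$. By disjointness $\sum_i r_i^2\le 9/\pi$. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\section{Points of almost minimal displacement}
\label{sec:displacement}

Let $g\in\Gamma\setminus\{\textup{id}\}$ have axis $a$ and set $\ell=\ell(g)$. The monotone limit
\[
h(z):=\lim_{t\to+\infty}\big(t-\sfd(a(t),z)\big)
\]
belongs to $\F$ and satisfies $h(a(t))=t$ and $h(gz)=h(z)+\ell$. For $\varepsilon>0$ we set
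\[
S(g,\varepsilon):=\{z\in\X\,:\,\sfd(z,gz)\le\ell+\varepsilon\}.
\]
We need connected pieces of this set whose size does not depend on $g$.

\begin{prop}
\label{prop:slices}
Suppose that $\ell>5\delta+2$ and $0<\varepsilon\le\frac1{16\kappa}$. For every compact interval $I$, the set $S(g,\varepsilon)\cap h^{-1}(I)$ is compact and connected, and its diameter is at most $|I|+20\delta+4$.
\end{prop}
\begin{proof}
Set $S=S(g,\varepsilon)$. By Lemma \ref{lemma:axis}.(i), every point of $S$ is within distance $5\delta+1$ of $a$. Since $h$ is $1$-Lipschitz and $h(a(t))=t$, this gives the bound on the diameter, and compactness follows.

For $z\in\X$ let $c_z\colon\R\to\X$ be the broken geodesic that runs through $[g^jz,g^{j+1}z]$ with constant speed on $[j,j+1]$, for every $j\in\Z$. The point $c_z(t)$ depends continuously on $(z,t)$.

We first show that $S$ is connected. The function $\sfd_g(z)=\sfd(z,gz)$ is smooth and $g$-invariant. It induces a proper function on $\langle g\rangle\backslash\X$, again by Lemma \ref{lemma:axis}.(i). If $z$ is a critical point of $\sfd_g$, the first variation formula shows that $c_z$ has no corners. Then $c_z$ is minimizing, so $\sfd(z,g^jz)=j\,\sfd_g(z)$ for all $j\ge 1$, and $\sfd_g(z)=\ell$ by \eqref{eq:translation_length}. Hence there are no critical points in $\{\sfd_g>\ell\}$. By properness, the flow of $-\nabla\sfd_g/|\nabla\sfd_g|^2$, stopped at the level $\ell+\varepsilon$, defines a retraction of $\X$ onto $S$. So $S$ is connected.

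We now retract $S$ onto $S\cap h^{-1}(I)$. Let $z\in S$. If $p\in[z,gz]$ then
\[
\sfd(p,gp)\le\sfd(p,gz)+\sfd(gz,gp)=\sfd(z,gz),
\]
so $c_z$ is contained in $S$. Moreover $\sfd(z,gz)-h(gz)+h(z)\le\varepsilon$. By Lemma \ref{lemma:two_endpoints}, the unit tangent vector of $[z,gz]$ is everywhere within distance $1$ of $\nabla h$, so $h$ is strictly increasing along this segment. Therefore $h\circ c_z$ is an increasing homeomorphism of $\R$.

Let $t(z)$ be the unique time at which $h\circ c_z$ equals the point of $I$ closest to $h(z)$. It depends continuously on $z\in S$, and it vanishes if $h(z)\in I$. The map $z\mapsto c_z(t(z))$ is the required retraction, so $S\cap h^{-1}(I)$ is connected.
\end{proof}

\section{The flow of calibrated pairs}
\label{sec:pairs}

Let $R,\beta>0$. We denote by $\Pair(R,\beta)$ the set of quadruples $(\gamma,\gamma',u,w)$, where $\gamma,\gamma'$ are geodesic lines and $u,w\in\F$, such that for every $t\in\R$
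\begin{equation}
\label{eq:pair}
\begin{gathered}
\sfd(\gamma(t),\gamma'(t))\le R,\\
u(\gamma(t))=u(\gamma'(t))=w(\gamma(t))=t,\qquad w(\gamma'(t))=t-\beta.
\end{gathered}
\end{equation}
Thus both lines are calibrated by both functions, while $u-w$ equals $0$ on $\gamma$ and $\beta$ on $\gamma'$. We call these quadruples \emph{calibrated pairs}, and we endow $\Pair(R,\beta)$ with the topology of locally uniform convergence.

\begin{prop}
\label{prop:existence}
If geodesic rays do not diverge uniformly in $\X$, then $\Pair(R,\beta)\ne\emptyset$ for some $R,\beta>0$.
\end{prop}
\begin{proof}
By assumption there are $\theta,A>0$, times $T_n\to+\infty$ and geodesics $\gamma_n,\gamma_n'$, issuing from a point $x_n$ at an angle at least $\theta$, such that $\sfd(\gamma_n(T_n),\gamma_n'(T_n))\le A$. By Lemma \ref{lemma:hyp}.(i) we have $\sfd(\gamma_n(t),\gamma_n'(t))\le R:=A+4\delta$ for all $t\in[0,T_n]$. We set
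\[
y_n=\gamma_n(T_n),\qquad u_n=\sfd(x_n,\cdot),\qquad w_n=T_n-\sfd(y_n,\cdot).
\]
For $t\in[0,T_n]$ it holds that $u_n(\gamma_n(t))=u_n(\gamma_n'(t))=w_n(\gamma_n(t))=t$. The function
\[
f_n(t):=t-w_n(\gamma_n'(t))=t+\sfd(y_n,\gamma_n'(t))-T_n
\]
is non-decreasing by the triangle inequality, and $f_n(T_n)\le A$.

We claim that $f_n(1)$ is bounded away from zero. The path from $\gamma_n(-1)$ to $\gamma_n'(1)$ through $x_n$ turns by an angle at least $\theta$. Since $M$ is compact, there exists $c>0$, independent of $n$, such that $\sfd(\gamma_n(-1),\gamma_n'(1))\le2-c$. Then
\[
T_n+1=\sfd(\gamma_n(-1),y_n)\le2-c+\sfd(\gamma_n'(1),y_n),
\]
i.e. $f_n(1)\ge c$.

Let $L_n=\lfloor\sqrt{T_n}\rfloor$. On one of the intervals $[jL_n,(j+1)L_n]$, with $1\le j\le L_n-2$, the function $f_n$ varies by at most $A/(L_n-2)$. Let $t_n$ be its midpoint. Up to a subsequence, $f_n(t_n+t)$ converges to the same number $\beta\in[c,A]$ for every $t\in\R$.

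After moving the $n$-th configuration by an element of $\Gamma$, we may assume that the points $\gamma_n(t_n)$ are bounded. Then $x_n$ and $y_n$ go to infinity, and
\[
\big(\gamma_n(t_n+\cdot),\ \gamma_n'(t_n+\cdot),\ u_n-t_n,\ w_n-t_n\big)
\]
subconverges to a quadruple that satisfies \eqref{eq:pair}.
\end{proof}

The space $\Pair(R,\beta)$ carries a flow and an action of $\Gamma$, which commute:
\[
\begin{aligned}
\Phi_t(\gamma,\gamma',u,w)&=(\gamma(t+\cdot),\gamma'(t+\cdot),u-t,w-t),\\
g(\gamma,\gamma',u,w)&=(g\gamma,g\gamma',u\circ g^{-1},w\circ g^{-1}).
\end{aligned}
\]
We say that $P\in\Pair(R,\beta)$ is \emph{recurrent} if there are $T_n\to+\infty$ and $g_n\in\Gamma$ such that $g_n^{-1}\Phi_{T_n}P\to P$.

\begin{lemma}
\label{lemma:recurrent}
If $\Pair(R,\beta)$ is not empty then it contains a recurrent element.
\end{lemma}
\begin{proof}
The map $(\gamma,\gamma',u,w)\mapsto\gamma(0)$ is $\Gamma$-equivariant, and it is proper by Ascoli-Arzel\`a's Theorem. So the action of $\Gamma$ is properly discontinuous, and the quotient $\Gamma\backslash\Pair(R,\beta)$ is compact and metrizable. Let $\mu$ be an ergodic probability measure for the time-one map of the quotient flow. By Birkhoff's theorem, applied to a countable basis of open sets, $\mu$-almost every point returns with positive frequency to each of its neighbourhoods. Every lift of such a point is recurrent.
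\end{proof}

\section{The proofs of Theorems \ref{theo:main} and \ref{theo:strips}}
\label{sec:proof_main}

The strategy is to prove that calibrated pairs do not exist. The key step, which holds in every dimension, joins the two lines of a recurrent pair by critical points of $u-w$.

\begin{prop}
\label{prop:key}
Let $(\gamma,\gamma',u,w)\in\Pair(R,\beta)$ be recurrent. Then there exists a compact connected set $C\subseteq\X$, containing $\gamma(0)$ and $\gamma'(0)$, such that for every $z\in C$:
\begin{itemize}
\item[(i)] $\nabla u(z)=\nabla w(z)$;
\item[(ii)] the line through $z$ tangent to $\nabla u(z)$ lies in a bounded neighbourhood of $\gamma$.
\end{itemize}
\end{prop}
\begin{proof}
Set $z_0=\gamma(0)$ and $z_1=\gamma'(0)$. Let $T_n$ and $g_n$ be given by recurrence, so that
\begin{equation}
\label{eq:return}
\begin{aligned}
g_n^{-1}\gamma(T_n+\cdot)&\to\gamma,\qquad& g_n^{-1}\gamma'(T_n+\cdot)&\to\gamma',\\
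u\circ g_n-T_n&\to u,& w\circ g_n-T_n&\to w,
\end{aligned}
\end{equation}
locally uniformly. The first row gives
\begin{equation}
\label{eq:displacement}
\sfd(z_i,g_nz_i)=T_n+o(1)\quad\text{for } i=0,1.
\end{equation}
In particular $g_n\ne\textup{id}$ for large $n$. Let $a_n$ be an axis of $g_n$, let $\ell_n=\ell(g_n)$, and let $h_n\in\F$ be the function associated to $a_n$ in Section \ref{sec:displacement}.

\emph{Step 1: $\ell_n=T_n+o(1)$.} Set $L=2\delta+1$, $p=\gamma(L)$ and $q=\gamma(-L)$. Since $\sfd(g_nz_0,\gamma(T_n))\to0$, we have $(p,g_nz_0)_{z_0}\to L$. The points
\[
g_n^{-1}z_0,\qquad g_n^{-1}\gamma(T_n-L),\qquad g_n^{-1}\gamma(T_n)
\]
lie on a geodesic in this order, and the last two converge to $q$ and $z_0$. Hence also $(g_n^{-1}z_0,q)_{z_0}\to L$. Applying \eqref{eq:hyp} twice we get
\[
0=(p,q)_{z_0}\ge\min\big\{(p,g_nz_0)_{z_0},\ (g_nz_0,g_n^{-1}z_0)_{z_0},\ (g_n^{-1}z_0,q)_{z_0}\big\}-2\delta.
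\]
So $(g_nz_0,g_n^{-1}z_0)_{z_0}\le2\delta$ for large $n$.

Lemma \ref{lemma:axis}.(ii) now gives $\ell_n\ge\sfd(z_0,g_nz_0)-6\delta$, and then Lemma \ref{lemma:axis}.(i) gives $\sfd(z_0,a_n)\le8\delta$. We choose $p_n\in a_n$ with $\sfd(z_0,p_n)\le8\delta$. As these points lie in a fixed ball, the second row of \eqref{eq:return} applies to them:
\[
\ell_n=\sfd(p_n,g_np_n)\ge u(g_np_n)-u(p_n)=T_n+o(1).
\]
The opposite inequality follows from \eqref{eq:translation_length} and \eqref{eq:displacement}.

\emph{Step 2: construction of $C$.} By Step 1 and \eqref{eq:displacement}, there are positive numbers $\varepsilon_n\to0$ such that $z_0,z_1\in S(g_n,\varepsilon_n)$. We define
\[
C_n:=\{z\in S(g_n,\varepsilon_n)\,:\,|h_n(z)-h_n(z_0)|\le R\}.
\]
This set contains $z_0$ and $z_1$, because $\sfd(z_0,z_1)\le R$. For large $n$, Proposition \ref{prop:slices} says that $C_n$ is compact, connected and contained in the fixed ball $\overline B(z_0,2R+20\delta+4)$. Up to a subsequence, $C_n$ converges in the Hausdorff distance to a compact connected set $C$ containing $z_0$ and $z_1$.

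\emph{Step 3: proof of (i).} Let $z\in C$ and choose $\zeta_n\in C_n$ converging to $z$. Let $c_n\colon[0,D_n]\to\X$ parametrize $[\zeta_n,g_n\zeta_n]$. Since $\ell_n\le D_n\le\ell_n+\varepsilon_n$, we have $D_n=T_n+o(1)$. On the other hand, \eqref{eq:return} gives
\[
u(g_n\zeta_n)-u(\zeta_n)=T_n+o(1),\qquad w(g_n\zeta_n)-w(\zeta_n)=T_n+o(1).
\]
Applying Lemma \ref{lemma:two_endpoints} to $u$ and to $w$, we obtain
\begin{equation}
\label{eq:directions}
\sup_{t\in[0,D_n]}\big(|\dot c_n(t)-\nabla u(c_n(t))|+|\dot c_n(t)-\nabla w(c_n(t))|\big)\longrightarrow0.
\end{equation}
So $\dot c_n(0)$ converges both to $\nabla u(z)$ and to $\nabla w(z)$, which proves (i).

\emph{Step 4: proof of (ii).} Let $\lambda$ be the line with $\dot\lambda(0)=\nabla u(z)$. The endpoints of $c_n$ are at bounded distance from $\gamma(0)$ and $\gamma(T_n)$. By Lemma \ref{lemma:hyp}.(iii) there exists $D'$ such that every $c_n$ lies in the $D'$-neighbourhood of $\gamma([0,T_n])$. Since $c_n(t)\to\lambda(t)$ for every $t\ge0$, the positive half of $\lambda$ is within distance $D'$ of $\gamma$.

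For the negative half we use the segments $g_n^{-1}c_n$, which end at $\zeta_n$. By \eqref{eq:directions}, their final velocity differs by $o(1)$ from $\nabla(u\circ g_n)(\zeta_n)$, which converges to $\nabla u(z)$ by \eqref{eq:return}. Hence $g_n^{-1}c_n(D_n-t)\to\lambda(-t)$ for every $t\ge0$. For fixed $t$, the point $g_n^{-1}c_n(D_n-t)$ is within distance $D'$ of a point $g_n^{-1}\gamma(T_n-s_n)$, and the sequence $s_n$ is bounded because both $g_n^{-1}c_n(D_n-t)$ and $g_n^{-1}\gamma(T_n)$ are bounded. By \eqref{eq:return} we conclude that $\sfd(\lambda(-t),\gamma)\le D'$.
\end{proof}

We can now prove the two theorems together.

\begin{proof}[Proof of Theorems \ref{theo:main} and \ref{theo:strips}]
Suppose that geodesic rays do not diverge uniformly. Proposition \ref{prop:existence} and Lemma \ref{lemma:recurrent} give a recurrent element $(\gamma,\gamma',u,w)$ of some $\Pair(R,\beta)$, with $\beta>0$. Let $C$ be as in Proposition \ref{prop:key} and set $b=u-w$, a $C^1$ function with Lipschitz gradient. Since $C$ is connected, $b(\gamma(0))=0$ and $b(\gamma'(0))=\beta$, we have $b(C)\supseteq[0,\beta]$.

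Let $z\in C$. The integral curves of $\nabla u$ and $\nabla w$ through $z$ are geodesic lines with the same initial velocity, so they coincide. This common line consists of critical points of $b$, hence $b$ is constant on it. It meets every level set of $u$, and it is contained in $\Strip(\gamma)$. Therefore, for every $t\in\R$, the set
\[
A_t:=\Strip(\gamma)\cap\{u=t\}\cap\{\nabla b=0\}
\]
satisfies $b(A_t)\supseteq[0,\beta]$. By Lemma \ref{lemma:Sard}, no $A_t$ is countably $2$-rectifiable.

If $\dim\X=3$ this is absurd, because $\{u=t\}$ is a $C^1$ surface. It is absurd also under the assumptions of Theorem \ref{theo:strips}. Indeed $\Strip(\gamma)$ is a countable union of closed sets, and the intersection of a countably $3$-rectifiable Borel set with almost every level set of a Lipschitz function is countably $2$-rectifiable (cp. \cite[Theorem 3.2.22]{Fed69}). So geodesic rays diverge uniformly.

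It remains to deduce visibility. Fix $\theta>0$ and let $T$ be the time given by uniform divergence for $\theta$ and $A=4\delta$. Let $y,y'$ be two points of a segment at distance at least $T+2\delta$ from a point $x$. By Lemma \ref{lemma:hyp}.(ii) we have $(y,y')_x\ge T$. By Lemma \ref{lemma:hyp}.(i), the segments $[x,y]$ and $[x,y']$ are at distance at most $4\delta$ at time $T$. So their angle at $x$ is smaller than $\theta$.
\end{proof}

\begin{cor}
\label{cor:transitive}
Let $M$ be as in Theorem \ref{theo:main} or in Theorem \ref{theo:strips}. For every $x\in\X$, the endpoint map from the unit sphere of $T_x\X$ to the Gromov boundary $\partial\X$ is a homeomorphism. The geodesic flow on the unit tangent bundle of $M$ is topologically transitive.
\end{cor}
\begin{proof}
The endpoint map is continuous and surjective, because $\X$ is proper, geodesic and hyperbolic. It is injective because geodesic rays diverge, so it is a homeomorphism by compactness. The second statement follows from Eberlein's theorem \cite{Ebe72}: the geodesic flow of a closed manifold without conjugate points is topologically transitive if its universal cover is a uniform visibility manifold.
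\end{proof}

\begin{obs}
\label{rmk:dimension}
If $\dim M\ge4$ the level sets of $u$ have dimension at least three. In these dimensions a function with Lipschitz gradient can be non-constant on a connected set of critical points, by Whitney's examples \cite{Whi35}. Proposition \ref{prop:key} shows that divergence can fail only if $u-w$ is a function of this kind. We are not able to exclude this possibility.
\end{obs}

\section{The proof of Theorem \ref{theo:example}}

We write the metric as
\[
dr^2+\frac{dx^2}{m(r)}+\frac{dy^2}{n(r)},\qquad m=\frac1{1+e^{-2r}},\qquad n=\frac1{1+e^{2r}}.
\]
Then $m+n=1$ and $m'=-n'=2mn$. The metric dominates the Euclidean one, so it is complete. As for every doubly warped product over a line, the curvature operator is diagonal in the coordinate planes. Their sectional curvatures are
\[
K_{rx}=-(2n-n^2),\qquad K_{ry}=-(2m-m^2),\qquad K_{xy}=mn.
\]
So all sectional curvatures lie in $[-1,\frac14]$.

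Every geodesic has two constant momenta $a,c\in\R$, and it satisfies
\begin{equation}
\label{eq:geodesic}
\dot x=am,\qquad\dot y=cn,\qquad\ddot r=-\tfrac12(a^2m'+c^2n'),\qquad\dot r^2=1-a^2m-c^2n.
\end{equation}
The curvature $K_{xy}$ is positive. Nevertheless, thanks to the identity $m+n=1$, every geodesic can be compared with a geodesic of a negatively curved surface.

\begin{lemma}
\label{lemma:no_conjugate}
The metric has no conjugate points.
\end{lemma}
\begin{proof}
We fix a geodesic segment and a variation $(\sigma,\xi,\eta)$ of the coordinates $(r,x,y)$ that vanishes at the endpoints. Differentiating twice the energy $\frac12\int(\dot r^2+\dot x^2/m+\dot y^2/n)$ and completing the squares, we find that the index form is
\begin{equation}
\label{eq:index}
I=\int\Big(\dot\sigma^2-\tfrac12(a^2m''+c^2n'')\sigma^2+\frac{(\dot\xi-am'\sigma)^2}{m}+\frac{(\dot\eta-cn'\sigma)^2}{n}\Big)\,dt.
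\end{equation}
We must show that $I>0$ for every non-zero variation. This is clear if $\sigma\equiv0$, and also if $a^2=c^2$, because then the second term vanishes. The map $(r,x,y)\mapsto(-r,y,x)$ is an isometry that exchanges $a$ and $c$. So we may assume that $\sigma\not\equiv0$ and $c^2>a^2$.

Set $c_0=\sqrt{c^2-a^2}$ and $\eta_0=(c_0/c)\eta$. Since $m+n=1$, we have
\[
a^2m'+c^2n'=c_0^2n',\qquad a^2m''+c^2n''=c_0^2n''.
\]
We drop the third term of \eqref{eq:index} and multiply the fourth one by $c_0^2/c^2\le1$. This gives
\[
I\ge I_0:=\int\Big(\dot\sigma^2-\tfrac12c_0^2n''\sigma^2+\frac{(\dot\eta_0-c_0n'\sigma)^2}{n}\Big)\,dt.
\]

Now define $y_0(t)$ by $\dot y_0=c_0n(r(t))$. By \eqref{eq:geodesic} we have $\ddot r=-\frac12c_0^2n'$, so $(r,y_0)$ is a constant speed geodesic of the surface $dr^2+dy^2/n$. The computation that gave \eqref{eq:index} shows that $I_0$ is its index form, evaluated at the non-zero variation $(\sigma,\eta_0)$. This surface has curvature $-(2m-m^2)<0$, hence $I_0>0$.
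\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:example}]
It remains to construct the geodesics. For $1<c<\frac{11}{10}$ and $|a|\le\frac12$, let $\gamma_{a,c}$ be the geodesic issuing from the origin with momenta $a,c$ and $\dot r(0)<0$. By \eqref{eq:geodesic},
\[
\dot r^2=(c^2-a^2)(m-m_*),\qquad\text{where}\quad m_*=\frac{c^2-1}{c^2-a^2}\in\big(0,\tfrac12\big),
\]
and $\ddot r>0$. Since $m(0)=\frac12$, such a geodesic exists. Its coordinate $r$ decreases until $m(r)=m_*$, and then returns symmetrically to $0$ at a time $T_{a,c}$. As $c\to1$ we have $m_*\to0$, so the minimum of $r$ tends to $-\infty$ and $T_{a,c}\to+\infty$.

Using $dm=2m(1-m)\,dr$, $m\le\frac12$ and $c^2-a^2\ge\frac34$, we compute
\begin{equation}
\label{eq:integral}
\int_0^{T_{a,c}}m\,dt=\int_{m_*}^{1/2}\frac{dm}{(1-m)\sqrt{(c^2-a^2)(m-m_*)}}\le\frac{2\sqrt2}{\sqrt{c^2-a^2}}<4.
\end{equation}
Since $\dot x=am$, the geodesic $\gamma_{1/2,c}$ is at time $T_{1/2,c}$ at a point $(0,\bar x,\bar y)$ with $0<\bar x<2$. Its mirror image $\gamma_{-1/2,c}$ is at the same time at $(0,-\bar x,\bar y)$. The vector $\partial_x$ has norm $\sqrt2$ on $\{r=0\}$, so the distance between these two points is at most $4\sqrt2<6$.

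In the orthonormal coordinate frame at the origin, the two initial velocities differ only in the $x$-component, which equals $\pm\frac1{2\sqrt2}$. So their angle is $2\arcsin\frac1{2\sqrt2}>\frac12$, independently of $c$. Any sequence $c_n\to1$ gives the required geodesics.
\end{proof}

\begin{obs}
\label{rmk:Jacobi}
The same failure is visible at the linear level. Let $J_c$ be the Jacobi field along $\gamma_{0,c}$ obtained by differentiating $\gamma_{a,c}$ at $a=0$. The coordinates $r$ and $y$ are even in $a$, so $J_c(t)=\big(\int_0^tm\big)\,\partial_x$. Hence $J_c(0)=0$ and $|J_c'(0)|=1/\sqrt2$, while $|J_c(T_{0,c})|<6$ by \eqref{eq:integral}. Since $T_{0,c}\to+\infty$ as $c\to1$, the Jacobi fields vanishing at the origin do not grow uniformly in the direction of the geodesic.
\end{obs}

\begin{thebibliography}{CKW21}

\bibitem[Bat93]{Bat93} S.M. Bates. Toward a precise smoothness hypothesis in Sard's theorem. \emph{Proc. Amer. Math. Soc.}, 117:279--283, 1993.

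\bibitem[Cav24]{Cav24} N. Cavallucci. Otal-Peign\'e's Theorem for Gromov-hyperbolic spaces. arXiv:2412.10801, 2024.

\bibitem[CKW21]{CKW21} V. Climenhaga, G. Knieper and K. War. Uniqueness of the measure of maximal entropy for geodesic flows on certain manifolds without conjugate points. \emph{Adv. Math.}, 376:107452, 2021.

\bibitem[CS86]{CS86} C.B. Croke and V. Schroeder. The fundamental group of compact manifolds without conjugate points. \emph{Comment. Math. Helv.}, 61:161--175, 1986.

\bibitem[Ebe72]{Ebe72} P. Eberlein. Geodesic flow in certain manifolds without conjugate points. \emph{Trans. Amer. Math. Soc.}, 167:151--170, 1972.

\bibitem[Ebe73]{Ebe73} P. Eberlein. When is a geodesic flow of Anosov type? I. \emph{J. Differential Geom.}, 8:437--463, 1973.

\bibitem[EO76]{EO76} J.-H. Eschenburg and J.J. O'Sullivan. Growth of Jacobi fields and divergence of geodesics. \emph{Math. Z.}, 150:221--237, 1976.

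\bibitem[Fed69]{Fed69} H. Federer. \emph{Geometric measure theory}. Springer, 1969.

\bibitem[FFR09]{FFR09} A. Fathi, A. Figalli and L. Rifford. On the Hausdorff dimension of the Mather quotient. \emph{Comm. Pure Appl. Math.}, 62:445--500, 2009.

\bibitem[Gre54]{Gre54} L.W. Green. Surfaces without conjugate points. \emph{Trans. Amer. Math. Soc.}, 76:529--546, 1954.

\bibitem[Gre56]{Gre56} L.W. Green. Geodesic instability. \emph{Proc. Amer. Math. Soc.}, 7:438--448, 1956.

\bibitem[IK14]{IK14} S. Ivanov and V. Kapovitch. Manifolds without conjugate points and their fundamental groups. \emph{J. Differential Geom.}, 96:223--240, 2014.

\bibitem[Kni25]{Kni25} G. Knieper. Uniqueness of the measure of maximal entropy for geodesic flows on coarse hyperbolic manifolds without conjugate points. arXiv:2511.03672, 2025.

\bibitem[Mat03]{Mat03} J.N. Mather. Total disconnectedness of the quotient Aubry set in low dimensions. \emph{Comm. Pure Appl. Math.}, 56:1178--1183, 2003.

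\bibitem[PR23]{PR23} R. Potrie and R.O. Ruggiero. The stability conjecture for geodesic flows of compact manifolds without conjugate points and quasi-convex universal covering. arXiv:2311.12979, 2023.

\bibitem[Whi35]{Whi35} H. Whitney. A function not constant on a connected set of critical points. \emph{Duke Math. J.}, 1:514--517, 1935.

\bibitem[Wu24]{Wu24} W. Wu. On ergodic properties of geodesic flows on uniform visibility manifolds without conjugate points. arXiv:2405.11635, 2024.

\end{thebibliography}

\end{document}
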